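\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Covering growth, Lyapunov exponents and generic pathological foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
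We consider volume preserving diffeomorphisms with a dominated splitting into three bundles. On a $C^1$ open and dense set of them, no foliation tangent to the middle bundle is absolutely continuous. This holds in every dimension, with no assumption on the leaves, and it proves a conjecture of Saghin and Xia in the $C^1$ topology. For $2\le r\le\infty$, we also show that if a $C^r$ generic partially hyperbolic diffeomorphism is dynamically coherent, then its center foliation is singular on the set where the Lyapunov exponents are nonzero. As an application, pathological weak unstable foliations are $C^1$ open and $C^\infty$ dense near hyperbolic automorphisms of tori of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, with a smooth volume $m$ of total mass one. For $r\in\{1,2,\dots,\infty\}$, let $\Diff^r_m(M)$ be the space of $C^r$ diffeomorphisms preserving $m$. A $Df$-invariant splitting $TM=E^1\oplus\dots\oplus E^k$ is \emph{dominated} if, for some $l\ge1$,
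$$\|Df^lu\|<\tfrac12\|Df^lv\|$$
whenever $u\in E^i_x$ and $v\in E^j_x$ are unit vectors and $i<j$.

Fix positive integers with $d_1+d_2+d_3=d$. Let $\cD^r$ be the set of $f\in\Diff^r_m(M)$ having a dominated splitting $E^1\oplus E^2\oplus E^3$ with these dimensions. Let $\cP^r\subset\cD^r$ be the set of \emph{partially hyperbolic} ones, for which $E^1$ is uniformly contracted and $E^3$ is uniformly expanded. In that case we also write $E^s\oplus E^c\oplus E^u$. Both sets are $C^1$ open, and the splitting depends continuously on $f$.

Our foliations are continuous, with $C^1$ leaves. A \emph{center foliation} is a foliation tangent to $E^2$. More generally, a \emph{center leaf} is any complete connected immersed $C^1$ manifold of dimension $d_2$ tangent to $E^2$. A map $f\in\cP^r$ is \emph{dynamically coherent} if it has invariant foliations $W^{cs}$ and $W^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. Their intersection is then a center foliation $W^c$.

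We say that a foliation is \emph{singular on} a set $X$ if some Borel subset of $X$, of full volume in $X$, meets every leaf in a set of zero leaf volume. It is \emph{pathological} if it is singular on $M$. A foliation that is singular on a set of positive volume is not absolutely continuous, whether one defines this by holonomies or by conditional measures.

The first pathological example is due to Katok (see \cite{Mi}). Shub and Wilkinson \cite{SW} found open sets of them, with circles as center leaves; see also Ruelle and Wilkinson \cite{RW}. Baraviera and Bonatti \cite{BB} treated $C^1$ perturbations of time one maps of Anosov flows, and Hirayama and Pesin \cite{HP} treated compact center leaves of any dimension. In these situations the leaves cannot grow exponentially, and a nonzero center exponent is the obstruction.

Saghin and Xia \cite{SX} allowed the leaves to grow. Near a linear automorphism of a torus they computed the volume growth of the weak unstable foliation from homology, and made the Lyapunov exponent exceed it. This gave an open set of non-absolutely continuous examples accumulating on the automorphism. They conjectured that absolute continuity of the center foliation fails for generic volume preserving partially hyperbolic diffeomorphisms \cite[Conjecture 1]{SX}. The survey \cite{RRU1} asks for a $C^1$ open and $C^\infty$ dense set. Gogolev \cite{Go} obtained such a set among partially hyperbolic Anosov diffeomorphisms of $\T^3$, and asked about higher dimensions. Avila, Viana and Wilkinson \cite{AVW} described the absolutely continuous case near time one maps of geodesic flows on negatively curved surfaces. Costa and Micena \cite{CM} gave open sets of examples with two dimensional noncompact leaves. All these results rely on a model for the center foliation.

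Our first result, Theorem \ref{thmA}, needs no model. \emph{For every $r\ge1$ and every $f$ in a $C^1$ open and dense subset of $\cD^r$, some invariant set of positive volume meets every center leaf in a set of Hausdorff dimension at most $d_2-\theta$, where $\theta=\theta(f)>0$. For $r\ge2$ this set has full volume on a $C^1$ open and dense subset of $\cP^r$.} Thus the conjecture holds in the $C^1$ topology.

The proof keeps the scheme of \cite{SX}, which compares a geometric growth with a Lyapunov growth. In place of homology we use a covering estimate, as in Ruelle's inequality \cite{Ru}. The new point is that the center leaves of a map $g$ that is $C^0$ close to $f$ obey the covering estimate given by the derivative of $f$. The exponents of $g$, however, can differ from those of $f$ by a definite amount.

Our second result, Theorem \ref{thmB}, concerns higher topologies. \emph{For $2\le r\le\infty$ and every dynamically coherent $f$ in a $C^r$ residual subset of $\cP^r$, the foliation $W^c$ is singular on the set of points whose Lyapunov exponents are all nonzero.} We show that absolute continuity forces $k^2$ relations on an array of orbits which is determined by $2k+1$ points. For large $k$, a random smooth perturbation destroys all such arrays. This extends the open and dense statement of \cite{Go} to perturbations of hyperbolic automorphisms in every dimension. We do not settle the conjecture in the $C^r$ topology, $r\ge2$, in the presence of zero exponents or without dynamical coherence.

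Section 2 contains the covering estimate, and Section 3 compares it with the Lyapunov exponents. Section 4 proves the $C^1$ result. In Section 5 we derive the relations imposed by absolute continuity, and in Section 6 we destroy them. Section 7 contains the examples.

\section{Covering growth}

In this section and the next we fix $f\in\cD^1$ and a splitting $E^2=F'\oplus F$ such that $E^1\oplus F'\oplus F\oplus E^3$ is dominated. We require $p=\dim F\ge1$ and allow $F'=0$. The continuation of a bundle $E$ for a nearby map $g$ is written $E_g$. By \cite{Gou} we may choose the metric so that domination holds in one step and the four bundles are almost orthogonal. Our conclusions do not depend on this choice.

We use $\exp_w^{-1}$ as a chart at $w$, and write $(y'-y)_w=\exp_w^{-1}y'-\exp_w^{-1}y$. Let $\cC(w)$ be the cone of vectors whose component in $(E^1\oplus F')_f(w)$ is no longer than their component in $(F\oplus E^3)_f(w)$. There are a $C^1$ neighborhood $\cU$ of $f$ and constants $\rho_0>0$, $K>1$ such that every $g\in\cU$ is $K$-Lipschitz and has the following properties.
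\begin{itemize}
\item[(a)] Let $L$ be a center leaf of $g$, $x\in L$ and $\dist(w,x)\le\rho_0$. In the chart at $w$, the intrinsic ball of radius $\rho_0$ about $x$ lies in a piece of $L$ which is the graph of a $\frac1{10}$-Lipschitz $C^1$ map from a ball in $E^2_f(w)$ to $(E^1\oplus E^3)_f(w)$.
\item[(b)] Let $y,y'$ be within $\rho_0$ of $w$, and $gy,gy'$ within $\rho_0$ of $w'$. If $(y'-y)_w\in\cC(w)$, then $(gy'-gy)_{w'}\in\cC(w')$.
\end{itemize}
Property (a) holds because $L$ is complete and $E^2_g$ is close to $E^2_f$. Property (b) holds because, in these charts, the average of $Dg$ along a segment is close to $Df(w)$, which maps the cone strictly inside the cone. Neither property uses a modulus of continuity for $Dg$.

Let $\sigma_1,\dots,\sigma_{d_2}$ be the singular values of $Df^n|E^2_f(x)$, and put
$$\varphi_n(x)=\sum_i\log\max(1,\sigma_i),\qquad
\La^+(f)=\lim_{n\to\infty}\frac1n\int\varphi_n\,dm .$$
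We call $\La^+(f)$ the \emph{covering growth}. By Oseledets' theorem it is the integral of the sum of the positive exponents of $f$ in $E^2$.

\begin{lem}\label{cover}
There is a constant $C_1$ such that, for every $n\ge1$ and every sufficiently small $\rho>0$, there is $\ep>0$ with the following property. Let $g\in\cU$ satisfy $\dist_{C^0}(f,g)<\ep$. Let $S$ be a Borel subset of a center leaf of $g$, of intrinsic diameter at most $\rho$, and let $x\in S$. Then $g^nS$ is a disjoint union of at most $C_1e^{\varphi_n(x)}$ Borel sets of intrinsic diameter at most $\rho$.
\end{lem}

\begin{proof}
Take $\rho$ so small that $K^n\rho\le\rho_0/2$ and that, in the charts at $x$ and $w=f^nx$, the map $f^n$ differs from $Df^n(x)$ by at most $\rho$ on the ball of radius $\rho$. This can be done uniformly in $x$. Take $\ep$ so small that $\dist_{C^0}(f^n,g^n)\le\rho/2$. For $y=\exp_xv\in S$ we obtain
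$$\|\exp_w^{-1}(g^ny)-Df^n(x)v\|\le2\rho .$$

Let $\pi$ be the projection onto $E^2_f$ along $(E^1\oplus E^3)_f$. It commutes with $Df^n$ and has norm at most $2$. Hence $\pi\exp_w^{-1}(g^nS)$ lies within $4\rho$ of the image under $Df^n(x)$ of the ball of radius $2\rho$ in $E^2_f(x)$. This neighborhood of an ellipsoid is covered by at most $C_1\prod_i\max(1,\sigma_i)$ disjoint cubes of diameter $\rho/2$, where $C_1$ depends only on $d_2$. The set $g^nS$ lies in the intrinsic ball of radius $\rho_0$ about $g^nx$. By (a), the part of $g^nS$ over each cube has intrinsic diameter at most $\rho$.
\end{proof}

\section{Lyapunov exponents}

For a continuous invariant bundle $E_g$, the \emph{integrated Lyapunov exponent} is
$$\La_E(g)=\int\log\Jac(Dg|E_g)\,dm .$$
It is continuous in the $C^1$ topology when $E$ is a bundle of a dominated splitting. The next statement plays the role of the criterion in \cite[Section 4]{SX}. It compares the exponent of $g$ with the covering growth of the other map $f$.

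\begin{prop}\label{crit}
For every $\kappa>0$ there are $\ep,\theta>0$ with the following property. If $g\in\cU$ satisfies
$$\dist_{C^0}(f,g)<\ep\qquad\text{and}\qquad\La_F(g)>\La^+(f)+\kappa,$$
then some $g$-invariant Borel set $Z$ with $m(Z)>0$ meets every center leaf of $g$ in a set of Hausdorff dimension at most $d_2-\theta$.
\end{prop}

\begin{proof}
Choose $n$ such that $\int\varphi_n\,dm\le n(\La^+(f)+\kappa/2)$ and $n\kappa/2\ge\log C_1+3$. Choose $\rho$ as in Lemma \ref{cover}, so small that $\varphi_n$ varies by at most $1$ on sets of diameter $\rho$. Let $\ep$ be given by the lemma. Put $G=g^n$ and
$$\chi=\log\Jac(DG|F_g)-\varphi_n-\log C_1,\qquad\chi_q=\sum_{j=0}^{q-1}\chi\circ G^j .$$
Then $\int\chi\,dm>3$. By Birkhoff's theorem, the set
$$Z_0=\{x:\chi_q(x)\ge3q\text{ for all large }q\}$$
has positive volume. Let $Z=\bigcup_{j\in\Z}g^jZ_0$. Since $g$ permutes its center leaves, it is enough to estimate $Z_0$.

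Let $P$ be an open ball in a center leaf, of intrinsic diameter at most $\rho$. We claim that
\begin{equation}\label{small}
\Vol\{y\in P:\chi_q(y)\ge2q\}\le Ce^{-q},
\end{equation}
with $C$ independent of $q$.

We construct nested finite partitions $\xi_q$ of $P$, starting with $\xi_0=\{P\}$, such that $G^qS$ has intrinsic diameter at most $\rho$ for each $S\in\xi_q$. To subdivide $S$, apply Lemma \ref{cover} to $G^qS$ and pull back the pieces. Give $P$ weight one, and divide the weight of each element equally among its nonempty pieces. The weights $a(S)$, $S\in\xi_q$, add up to one, and for every $y\in S$,
$$a(S)\ge\prod_{j=0}^{q-1}C_1^{-1}e^{-\varphi_n(G^jy)-1}.$$
Therefore
\begin{equation}\label{jac}
y\in S,\quad\chi_q(y)\ge2q\quad\Longrightarrow\quad\Jac(DG^q|F_g(y))\ge e^q/a(S).
\end{equation}

Fix $S\in\xi_q$ and $x\in S$. By (a), $S$ lies in a graph over a ball in $(F'\oplus F)_f(x)$. Slice this graph into $p$-dimensional disks $D$ by fixing the $F'$ coordinate. If $y,y'\in D\cap S$, then $(y'-y)_x\in\cC(x)$. Up to time $qn$, the $g$-orbits of $y$ and $y'$ stay within $K^n\rho\le\rho_0$ of the orbit of $x$. By (b), the vector $v=(G^qy'-G^qy)_w$ lies in $\cC(w)$, where $w=G^qx$. By (a), its component in $E^1\oplus E^3$ is at most one tenth of its component in $E^2$. Together these facts bound $\|v\|$ by a fixed multiple of its component in $F$. Thus $G^q(D\cap S)$ is a uniformly Lipschitz graph over a bounded subset of $F_f(w)$, and its $p$-dimensional measure is bounded by a constant.

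The plane $T_yD$ lies in $E^2_g(y)$ and is uniformly transverse to $F'_g(y)$. The projection onto $F_g$ along $F'_g$ is bounded and commutes with $Dg$, so
$$\Jac(DG^q|T_yD)\ge C^{-1}\Jac(DG^q|F_g(y)).$$
By \eqref{jac} and the area formula, the points of $D\cap S$ with $\chi_q\ge2q$ have $p$-volume at most $Ce^{-q}a(S)$. Integrating over the slices and summing over $S$ gives \eqref{small}.

Finally, let $\rho_1$ be such that $\chi$ varies by at most $1$ on sets of diameter $\rho_1$, and put $r_q=\rho_1K^{-nq}$. If $\chi_q(y)\ge3q$, then $\chi_q\ge2q$ on the ball of radius $r_q$ about $y$. Let $P'\subset P$ be compact. By \eqref{small}, for large $q$ an $r_q$-separated subset of $P'\cap\{\chi_q\ge3q\}$ has at most
$$Ce^{-q}r_q^{-d_2}=C'r_q^{-(d_2-\theta)}$$
points, where $\theta=1/(n\log K)$. So $P'\cap\bigcap_{q\ge q_0}\{\chi_q\ge3q\}$ has dimension at most $d_2-\theta$ for every $q_0$. Countably many such sets cover the intersection of $Z_0$ with the leaf.
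\end{proof}

\section{$C^1$ perturbations}

We need a form of the perturbation of Baraviera and Bonatti \cite{BB} in which the gain does not shrink with the $C^0$ size. The device is to repeat one model map on many small cubes. Perturbations of this kind appear in \cite{ACW1} and \cite{BKR}. We prove the simple version used here.

\begin{lem}\label{pert}
Let $f\in\Diff^1_m(M)$ have a dominated splitting $E\oplus F\oplus E^3$ into nonzero bundles, and let $\cU$ be a $C^1$ neighborhood of $f$. There is $\kappa>0$ such that, for every $\ep>0$, some $g\in\cU$ satisfies
$$\dist_{C^0}(f,g)<\ep\qquad\text{and}\qquad\La_F(g)>\La_F(f)+\kappa .$$
\end{lem}

\begin{proof}
Shrink $\cU$ so that the splitting of each $g\in\cU$ is close to that of $f$. By domination, no iterate of $f$ is the identity on an open set. By Baire's theorem there is then a non-periodic point $x_0$. Take a volume preserving chart at $x_0$ in which the three subspaces at $x_0$ are coordinate subspaces. Let $a$ be one of the coordinates of $F$, and $b$ one of the coordinates of $E^3$.

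Let $h$ be the time $t$ map of the field $(\partial_bH)\partial_a-(\partial_aH)\partial_b$, where $H$ is a nonzero smooth function with compact support in the open unit cube and $t>0$ is small. Then $h$ preserves volume, changes only $a$ and $b$, and is $C^1$ close to the identity. Since $\partial_a\partial_bH\not\equiv0$, the function $\partial_bh_b$ is not constant. Its integral over the unit cube is $1$, so Jensen's inequality gives
$$I=\int\log\partial_bh_b<0 .$$

Let $U$ be a small cube centered at $x_0$. Divide it into equal subcubes, and let $\Phi$ act on each by a rescaled copy of $h$, and as the identity outside $U$. Put $g=f\circ\Phi$. If $t$ is small, then $g\in\cU$ for every small $U$ and every subdivision.

Let $V$ be either $E^3$ or $F\oplus E^3$. Measure volumes in planes close to $V_f$ by projecting them to $V_f$ along the remaining bundles of $f$. This changes $\log\Jac(Dg|V_g)$ by a continuous coboundary. For these volumes, the Jacobian of $Df(x)$ on any such plane is $\Jac(Df|V_f(x))$. Since $\Phi$ preserves $m$, we get
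$$\La_V(g)-\La_V(f)=\int_U\log j_V\,dm,$$
where $j_V(x)$ is the Jacobian of $D\Phi(x)$ on $V_g(x)$ for the projected volumes.

Let $N$ be such that $f^{-i}\overline U\cap\overline U=\emptyset$ for $1\le i\le N$. We can let $N\to\infty$ as $U$ shrinks. For $x\in U$ we have $V_g(x)=Df^N V_g(f^{-N}x)$. By domination, $V_g(x)$ tends to the coordinate subspace $V_f(x_0)$ as $U$ shrinks, uniformly in $x\in U$ and in the subdivision. Hence $j_V$ is, up to a uniform $o(1)$, the determinant of the diagonal block of $D\Phi$ corresponding to $V$. For $V=E^3$ this is the rescaled function $\partial_bh_b$, and for $V=F\oplus E^3$ it is $1$. As $\La_F=\La_{F\oplus E^3}-\La_{E^3}$, we obtain
$$\La_F(g)-\La_F(f)=m(U)(-I+o(1)).$$
Fix $U$ so that the right side exceeds $\kappa=m(U)|I|/2$ for every subdivision. Refining the subdivision makes $\dist_{C^0}(f,g)$ arbitrarily small.
\end{proof}

We also use three known theorems. First, Avila, Crovisier and Wilkinson \cite{ACW1} proved that a generic $f\in\Diff^1_m(M)$ either has all its exponents equal to zero almost everywhere, or is ergodic and \emph{non-uniformly Anosov}. The latter means that there is a dominated splitting $E^-\oplus E^+$ such that, almost everywhere, the exponents are negative in $E^-$ and positive in $E^+$. Second, the same authors \cite[Theorem A$'$]{ACW2} proved that for $r\ge2$ a $C^1$ open and dense subset of $\cP^r$ consists of ergodic non-uniformly Anosov maps. Third, Avila \cite{Av} proved that $\Diff^\infty_m(M)$ is dense in $\Diff^1_m(M)$.

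\begin{thm}\label{thmA}
Let $1\le r\le\infty$. For every $f$ in a $C^1$ open and dense subset of $\cD^r$, there are an invariant Borel set $Z$ with $m(Z)>0$ and a number $\theta>0$ such that
$$\dim_H(Z\cap L)\le d_2-\theta\quad\text{for every center leaf $L$ of $f$.}$$
In particular, no center foliation of $f$ is absolutely continuous.

Moreover $m(Z)=1$, so that every center foliation is pathological, for $f$ in a residual subset of $\cD^1$ and, when $r\ge2$, for $f$ in a $C^1$ open and dense subset of $\cP^r$.
\end{thm}

\begin{proof}
Let $\mathcal O$ be the interior in $\cD^1$ of the set of maps for which such $Z$ and $\theta$ exist. We show that $\mathcal O$ is dense.

Domination prevents all exponents from being zero. So by \cite{ACW1} it suffices to approximate a non-uniformly Anosov $f\in\cD^1$. Either $\dim E^+>d_3$ or $\dim E^->d_1$. The desired property is the same for a map and for its inverse, so we may assume $\dim E^+>d_3$. Two dominated splittings have a common dominated refinement \cite[Appendix B]{BDV}. We can therefore take
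$$F=E^2\cap E^+\ne0,\qquad F'=E^2\cap E^-$$
in Section 2. The positive exponents in $E^2$ are exactly those in $F$, so $\La^+(f)=\La_F(f)$.

Let $\cU$ be an arbitrarily small open neighborhood of $f$ satisfying (a) and (b). Lemma \ref{pert}, with $E=E^1\oplus F'$, gives $\kappa$. Proposition \ref{crit} then gives $\ep$. The set
$$\{g\in\cU:\ \dist_{C^0}(f,g)<\ep,\ \La_F(g)>\La_F(f)+\kappa\}$$
is $C^1$ open. It is nonempty by the lemma, and it is contained in $\mathcal O$ by the proposition. Thus $\mathcal O$ is dense in $\cD^1$. By \cite{Av}, $\mathcal O\cap\cD^r$ is $C^1$ dense in $\cD^r$.

If $f\in\mathcal O$ is ergodic, then $m(Z)=1$. The last assertions now follow from \cite{ACW1} and \cite{ACW2}.
\end{proof}

\section{Absolute continuity and grids}

From now on $r\ge2$ and $f\in\cP^r$. We write $E^{cs}=E^s\oplus E^c$ and
$$\phi=\phi_f=\log\Jac(Df|E^u).$$
The invariant bundles are H\"older continuous, with exponent and constant locally uniform in the $C^2$ topology. The strong foliations $W^s$ and $W^u$ are absolutely continuous, with bounded densities \cite{PS}. Let $\cH$ be the set of Lyapunov regular points with no zero exponent. Let $\cH^+$ and $\cH^-$ be the subsets where some center exponent is positive, respectively negative. Thus $\cH=\cH^+\cup\cH^-$.

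Let $\ell$ be a positive integer and $\lambda$ a positive rational. A point $z$ is \emph{$(\ell,\lambda)$-hyperbolic} if there are projections $P_j$ of $T_{f^jz}M$, $j\in\Z$, with $Df\,P_j=P_{j+1}Df$ and
\begin{equation}\label{hyp}
\|Df^nP_j\|\le\ell e^{\lambda|j|/2-\lambda n},\qquad
\|Df^{-n}(I-P_j)\|\le\ell e^{\lambda|j|/2-\lambda n}\qquad(n\ge0).
\end{equation}

\begin{dfn}
A \emph{grid} with constants $(\ell,\lambda,k,\rho,c)$ is an array $z_{ij}$, $0\le i,j\le k$, of $(\ell,\lambda)$-hyperbolic points such that:
\begin{itemize}
\item[(G1)] for $n\ge0$, both $\dist(f^nz_{ij},f^nz_{i'j})$ and $\dist(f^{-n}z_{ij},f^{-n}z_{ij'})$ are at most $\rho e^{-\lambda n}$;
\item[(G2)] $\dist(f^nz_{ij},z_{i'j'})\ge ce^{-\sqrt{|n|}}$, unless $n=0$ and $(i,j)=(i',j')$;
\item[(G3)] for all $i,j$,
$$\sum_{n\in\Z}\big[\phi(f^nz_{ij})-\phi(f^nz_{i0})-\phi(f^nz_{0j})+\phi(f^nz_{00})\big]=0 .$$
\end{itemize}
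\end{dfn}

So the points of a column share their future, and the points of a row share their past. The series in (G3) converges exponentially, by (G1) and H\"older continuity. It is an analogue of the periodic cycle functionals of Katok and Kononenko \cite{KK}.

\begin{lem}\label{slow}
For almost every $x$ we have $\inf_{n\ne0}e^{\sqrt{|n|}}\dist(f^nx,x)>0$.
\end{lem}

\begin{proof}
Let $Y_n=\{x:\dist(f^nx,x)\le e^{-\sqrt n}\}$. If $n$ is large and $x,y\in Y_n$ lie in one plaque of $W^s$, then
$$\dist(x,y)\le2e^{-\sqrt n}+\tfrac12\dist(x,y).$$
So $Y_n$ meets each plaque in a set of diameter at most $4e^{-\sqrt n}$, and $m(Y_n)\le Ce^{-\sqrt n}$. By the Borel--Cantelli lemma, almost every point lies in only finitely many of the sets $Y_n$ and $f^nY_n$. Such a point is not periodic, and the lemma follows.
\end{proof}

We recall some facts from Pesin theory \cite{BP}. Every subset of $\cH$ of positive volume contains, for some $\ell$ and $\lambda$, a compact set $\Gamma$ of positive volume made of $(\ell,\lambda)$-hyperbolic points of the same index. Its points have local stable and unstable manifolds $W^-(x)$ and $W^+(x)$ of uniform size. After restricting to a piece of $\Gamma$ of small diameter, the following hold.
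\begin{itemize}
\item[(P1)] $\dist(f^{\mp n}x,f^{\mp n}y)\le\ell e^{-\lambda n}\dist(x,y)$ for $y\in W^\pm(x)$ and $n\ge0$.
\item[(P2)] The local manifolds partition $\Gamma$ into stable classes and into unstable classes. Each $W^+(x)$ meets each $W^-(y)$ transversally at one point. The holonomy along the $W^+$ leaves between two $W^-$ leaves is absolutely continuous, with Jacobian uniformly bounded above and below.
\item[(P3)] For almost every $x\in\Gamma$, the set $\Gamma\cap W^-(x)$ has positive volume in $W^-(x)$.
\end{itemize}
These facts remain true, with the same $\ell$ and $\lambda$, for compact subsets of $\Gamma$ of positive volume.

\begin{prop}\label{rigid}
Suppose that $f$ has an invariant foliation $W$ tangent to $E^{cs}$ which is not singular on $\cH^+$. Then there are $\ell,\lambda$ such that, for every $k\ge1$ and $\rho>0$, the map $f$ has a grid with constants $(\ell,\lambda,k,\rho,c)$ for some $c>0$.
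\end{prop}

\begin{proof}
\emph{The densities.} The class of Borel sets that are null in every leaf is closed under countable unions and under $f^{\pm1}$. So it contains an invariant set $Z$ of maximal volume. The invariant set $A=\cH^+\setminus Z$ has positive volume, and every subset of $A$ of positive volume meets some leaf in positive leaf volume.

Cover $M$ by finitely many foliation boxes, so that every small leafwise ball lies in a plaque of one of them. In a box $B$, let $\hat m$ be the projection of $m|_{A\cap B}$ to the space of plaques, and let $\mu_B=\int\Vol_P\,d\hat m(P)$. A $\mu_B$-null set becomes null in every leaf once we remove an $\hat m$-null set of plaques. Hence $m|_{A\cap B}=\varrho_B\,\mu_B$, with a density $\varrho_B$ that is positive and finite almost everywhere on $A\cap B$.

Put $\psi=\log\Jac(Df|E^{cs})$. By uniqueness of conditional measures, the functions $\varrho_{B'}/\varrho_B$ and $e^\psi(\varrho_{B'}\circ f)/\varrho_B$ are, where defined, locally constant along plaques outside a null subset of $A$. Remove an invariant null set from $A$. Then, for all $x,y\in A$ that are close in a leaf, the number
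$$D(x,y)=\log\varrho_B(y)-\log\varrho_B(x)$$
is independent of the box. It satisfies $D(x,z)=D(x,y)+D(y,z)$ and
\begin{equation}\label{coh}
D(fx,fy)=D(x,y)-\psi(y)+\psi(x).
\end{equation}

We now use Liv\v{s}ic's argument \cite{Li}. By Lusin's theorem, there is a compact set $\Omega\subset A$ with $m(\Omega)>m(A)/2$ on which all the functions $\log\varrho_B$, extended by zero, are continuous. By Birkhoff's theorem, there is a set $A'\subset A$ of positive volume whose points visit $\Omega$ with frequency greater than $1/2$ in both time directions. Two points of $A'$ are in $\Omega$ simultaneously at infinitely many positive times, and at infinitely many negative times. Let $x,y\in A'$. If their forward orbits stay close in the leaves and their distance tends to zero, then $D(f^nx,f^ny)\to0$ along a subsequence. So \eqref{coh} gives
\begin{equation}\label{fwd}
D(x,y)=\sum_{n\ge0}\big[\psi(f^ny)-\psi(f^nx)\big],
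\end{equation}
provided the series converges. Under the same assumptions on the backward orbits,
\begin{equation}\label{bwd}
D(x,y)=-\sum_{n<0}\big[\psi(f^ny)-\psi(f^nx)\big].
\end{equation}

\emph{The array.} Choose $\Gamma\subset A'$ as above, consisting of backward recurrent points that satisfy Lemma \ref{slow}. This fixes $\ell$ and $\lambda$. Given $k$ and $\rho$, shrink $\Gamma$ so that its diameter is very small, and in particular at most $\rho/\ell$.

Two points $x,y$ of one stable class lie in one local leaf of $W$, and so do their forward iterates. Indeed, let $y'$ be the point where $W^u_{loc}(y)$ meets the local leaf of $x$. Inductively, $f^ny'$ is the point where $W^u_{loc}(f^ny)$ meets the local leaf of $f^nx$. Its distance from $f^ny$ is therefore at most a constant times $\dist(f^nx,f^ny)$. Since $W^u$ is expanded, $y'=y$. Thus \eqref{fwd} applies to $x,y$.

If two points of one unstable class lie in one local leaf of $W$, so do their backward iterates. This follows by induction from (P1), because leafwise and ambient distances are comparable in a local leaf. Thus \eqref{bwd} applies to such a pair.

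By (P3), for some $b>0$ the points of $\Gamma$ whose stable class has leaf volume greater than $b$ form a set of positive volume. This set lies in $A$, so it meets some plaque of $W$ in positive leaf volume. Since $\Gamma\subset\cH^+$, the manifolds $W^-(x)$ have dimension less than $\dim E^{cs}$. Hence the plaque meets infinitely many stable classes of volume greater than $b$.

Send these classes to one fixed stable manifold by unstable holonomy. By (P2), the volumes of the images are bounded below. So $k+1$ of the images, numbered $0,\dots,k$, have an intersection $J$ of positive volume. Choose $w_0,\dots,w_k\in J$ independently, according to normalized volume. Let $z_{ij}\in\Gamma$ be the point of the $j$th class that is sent to $w_i$. Each column lies in a stable class, each row lies in an unstable class, and the whole array lies in one local leaf of $W$. Property (G1) follows from (P1).

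\emph{Property (G3).} By additivity,
$$D(z_{0j},z_{ij})-D(z_{00},z_{i0})=D(z_{i0},z_{ij})-D(z_{00},z_{0j}).$$
Apply \eqref{fwd} on the left and \eqref{bwd} on the right. This gives (G3) with $\psi$ in place of $\phi$. Since $f$ preserves $m$, the function $\phi+\psi$ is the coboundary of a continuous function. Its sum in (G3) telescopes, and vanishes by (G1). So (G3) holds for $\phi$.

\emph{Property (G2).} Suppose first that $i\ne i'$. Given $z_{ij}$, the point $z_{i'j'}$ has a bounded density on a stable manifold. So the probability that $\dist(f^nz_{ij},z_{i'j'})\le t$ is at most $Ct$. By the Borel--Cantelli lemma, almost surely (G2) holds for all these pairs, with some $c>0$.

Now let $i=i'$. As $n\to+\infty$, the point $f^nz_{ij}$ is exponentially close to $f^nz_{i''j}$ with $i''\ne i$, and the previous case applies. As $n\to-\infty$, it is exponentially close to $f^nz_{ij'}$, and Lemma \ref{slow} applies. It remains to exclude an equality $f^nz_{ij}=z_{ij'}$. For $n=0$ and $j\ne j'$, the two points lie in different classes. For $n\ne0$, the point $z_{ij'}$ would be backward asymptotic to $f^{-n}z_{ij'}$. Being backward recurrent, it would be periodic, contrary to Lemma \ref{slow}.
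\end{proof}

The next lemma takes us from $W^{cs}$ to $W^c$. It rests on the absolute continuity of $W^s$ inside the leaves of $W^{cs}$, for which we recall the argument of Pugh and Shub \cite{PS}.

\begin{lem}\label{fubini}
If $f$ is dynamically coherent and $W^{cs}$ is singular on $X$, then $W^c$ is singular on $X$.
\end{lem}

\begin{proof}
Let $Z\subset X$ have full volume in $X$ and be null in every leaf of $W^{cs}$. Let $Z'$ be the set of $y\in Z$ such that $Z\cap W^s_{loc}(y)$ has positive volume in $W^s_{loc}(y)$. By absolute continuity of $W^s$, the set $Z'$ has full volume in $X$.

Let $P$ be a small open disk in a leaf of $W^c$. The set $V=\bigcup_{y\in P}W^s_{loc}(y)$ is open in a leaf of $W^{cs}$. It suffices to prove that
\begin{equation}\label{coarea}
\int_P\Big(\int_{W^s_{loc}(y)}\chi\Big)\,dy\le C\int_V\chi
\end{equation}
for continuous $\chi\ge0$ with compact support in $V$. Indeed, the inequality then extends to the indicator function of $Z\cap V$, and shows that $Z'\cap P$ is null in $P$.

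Let $h:V\to P$ be the projection along $W^s$. Fix a smooth bundle close to $E^s\oplus E^u$. Its exponential disks define local $C^1$ retractions onto center plaques, with uniform bounds. Put $h_n(x)=f^{-n}p_nf^n(x)$, where $p_n$ is the retraction onto the center plaque of $f^nh(x)$. As $E^c$ dominates $E^s$, backward induction on $j$ in an adapted metric gives, for some $\gamma<1$,
$$\dist(f^jh_nx,f^jhx)\le C\gamma^{n-j}\dist(f^jx,f^jhx),\qquad0\le j\le n .$$
So $h_n\to h$ uniformly, and $\dist(f^jh_nx,f^jx)$ is exponentially small in $j$.

The maps $h_n$ are $C^1$ submersions, and $\ker Dh_n\to E^s$ by domination. The Jacobian of $Dh_n$ on $E^c(x)$ is a bounded multiple of
$$\Jac(Df^n|E^c(x))\big/\Jac(Df^n|E^c(h_nx)),$$
which is bounded by H\"older continuity. The coarea formula now gives \eqref{coarea} with $h_n^{-1}(y)$ in place of $W^s_{loc}(y)$ and with $C$ independent of $n$. These level sets converge to the stable leaves in the $C^1$ topology, and Fatou's lemma gives \eqref{coarea}.
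\end{proof}

\section{Smooth perturbations}

We cannot locate a grid in advance, so we perturb everywhere at random and count the possible positions of a grid. Counts of this type are familiar from prevalence proofs of embedding theorems \cite{SYC}. Here the dependence of the orbits on the parameters is controlled only over a finite time, and we work at one scale adapted to that time.

\begin{prop}\label{generic}
Let $f_0\in\cP^r$ and $\ell,\lambda$ be given. There are a $C^2$ open neighborhood $\cV\subset\cP^r$ of $f_0$, an integer $k$ and a number $\rho>0$ with the following property. For every $c>0$, the maps in $\cV$ having a grid with constants $(\ell,\lambda,k,\rho,c)$ form a closed subset of $\cV$ with empty interior in the $C^r$ topology.
\end{prop}

\begin{proof}
Choose $\cV$ so that the following bounds are uniform on it: the $C^2$ norm of $g$; a Lipschitz constant $K>1$ for $g^{\pm1}$; the H\"older exponent $\alpha\le1$ and the H\"older constant of $\phi_g$; and the domination estimate
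$$\|Dg^n|E^{cs}_g(x)\|\cdot\|(Dg^n|E^u_g(x))^{-1}\|\le C\gamma^n,\qquad\gamma<1 .$$
Put $\beta=\frac14\min(\alpha\lambda,\log\gamma^{-1})$, and choose $k$ such that
\begin{equation}\label{k}
k^2\beta>(2k+1)\,d\,(\lambda+\log K).
\end{equation}
The number $\rho<1$ will be chosen below, in terms of $\ell$, $\lambda$ and $\cV$ only.

A limit of grids with fixed constants is a grid. Indeed, the projections in \eqref{hyp} converge along a subsequence, and the series in (G3) converge uniformly. So the set in the statement is closed. Suppose that it contains a $C^s$ neighborhood in $\cP^r$ of some $f$, where $s$ is finite and $2\le s\le r$.

\emph{The family.} Let $T$ be a large even integer, and put
$$\delta=e^{-2\sqrt T},\qquad\eta=\delta^s,\qquad\sigma=K^{-T}e^{-\lambda T}.$$
Below, $o(\cdot)$ refers to $T\to\infty$, and implied constants are independent of $T$ and of the parameters.

Let $Q$ be a maximal $\delta$-separated subset of $M$. For $q\in Q$, let $\Pi$ be the projection onto $E^u_f(q)$ along $E^{cs}_f(q)$, and put
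$$B_q=\frac{\Pi}{d_3}-\frac{I-\Pi}{d_1+d_2}.$$
Then $\tr B_q=0$ and $\tr(\Pi B_q)=1$. Work in a fixed finite atlas of volume preserving charts. There is a smooth divergence free field $X_q$, supported in the ball $B(q,3\delta)$, such that
$$X_q(x)=\eta B_q(x-q)\ \text{ on }B(q,2\delta),\qquad\|X_q\|_{C^i}\le C\eta\delta^{1-i}\quad(i\le s).$$
To construct it, write the closed $(d-1)$-form dual to the linear field as the differential of a form with quadratic coefficients, and cut off that form at scale $\delta$.

For $t\in[0,1]^Q$, let $\Phi_t$ be the time one map of $\sum_qt_qX_q$, and let $g_t=f\circ\Phi_t$. The supports have bounded overlap, so the sum has $C^s$ norm $O(\delta)$. Thus $g_t\to f$ in $C^s$, uniformly in $t$. For large $T$, every $g_t$ has a grid.

Cover $M$ by $O(\sigma^{-d})$ closed sets of diameter at most $\sigma$. A \emph{label} of a grid consists of:
\begin{itemize}
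\item for each \emph{border} point $z_{i0}$ or $z_{0j}$, a set of the cover containing it;
\item for each $i,j\ge1$, a point $q_{ij}\in Q$ within $\delta$ of $z_{ij}$.
\end{itemize}
By (G2), the points $q_{ij}$ are distinct. Since $\#Q=e^{o(T)}$, the number of labels is at most
\begin{equation}\label{labels}
\exp\big((2k+1)\,d\,(\lambda+\log K)\,T+o(T)\big).
\end{equation}

We make the following claim. \emph{Suppose that $g=g_t$ and $g'=g_{t'}$ have grids $z$ and $z'$ with a common label, and that $t_q=t'_q$ for every $q$ other than the $q_{ij}$. Then}
\begin{equation}\label{claim}
|t'_{q_{ij}}-t_{q_{ij}}|\le e^{-\beta T}\qquad(i,j\ge1).
\end{equation}
The parameters having a grid with a given label form a closed set. By the claim and Fubini's theorem, it has Lebesgue measure at most $e^{-k^2\beta T}$. By \eqref{k} and \eqref{labels}, these sets cannot cover $[0,1]^Q$ for large $T$. This is a contradiction, so it remains to prove the claim.

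\emph{Comparing the orbits.} The maps $g$ and $g'$ agree outside $U=\bigcup_{i,j\ge1}B(q_{ij},4\delta)$. Fix $0\le i,j\le k$, and put
$$x_n=g^nz_{ij},\qquad x'_n=(g')^nz'_{ij},\qquad|n|\le T .$$
Since $\delta=o(e^{-\sqrt T})$, property (G2) shows that these points lie outside $\overline U$, except when $n=0$ and $i,j\ge1$. In that case $x_0$ and $x'_0$ lie within $\delta$ of $q=q_{ij}$, and far from the other balls of $U$. Put $\tau=t'_q-t_q$ in that case, and $\tau=0$ for a border point.

For a border point, both segments are orbits of $g$, so $\dist(x_n,x'_n)\le K^T\sigma=e^{-\lambda T}$. For a general point, compare with $z_{0j}$ when $n\ge0$ and with $z_{i0}$ when $n\le0$. By (G1), the vectors $v_n=\exp_{x_n}^{-1}x'_n$ satisfy
\begin{equation}\label{apriori}
\|v_n\|\le2\rho e^{-\lambda|n|}+e^{-\lambda T}.
\end{equation}

Let $A_n=Dg(x_n)$. Then $v_{n+1}=A_nv_n+R_n$, where $\|R_n\|\le C_2\|v_n\|^2$ for $n\ne0$ and
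$$\|R_0\|\le C_2\|v_0\|^2+O(\eta\delta|\tau|).$$
The constant $C_2$ depends only on $\cV$. Using the projections $P_n$ of the hyperbolic point $x_0$, we solve forward from $-T$ and backward from $T$:
\begin{align*}
P_nv_n&=Dg^{n+T}P_{-T}v_{-T}+\sum_{-T\le a<n}Dg^{n-a-1}P_{a+1}R_a,\\
(I-P_n)v_n&=Dg^{n-T}(I-P_T)v_T-\sum_{n\le a<T}Dg^{n-a-1}(I-P_{a+1})R_a .
\end{align*}
Let $\Sigma=\sum_{|n|\le T}\|v_n\|$. Summing over $n$ and using \eqref{hyp}, we find $C_3=C_3(\ell,\lambda)$ such that
$$\Sigma\le C_3\Big(e^{\lambda T/2}\big(\|v_{-T}\|+\|v_T\|\big)+\sum_ae^{\lambda|a|/2}\|R_a\|\Big).$$
By \eqref{apriori}, $e^{\lambda|a|/2}\|v_a\|\le3\rho$ for large $T$. We choose $\rho$ small enough for the exponential charts and such that $3\rho C_2C_3\le1/2$. The quadratic terms can then be absorbed on the left, and
\begin{equation}\label{sigma}
\Sigma=O\big(e^{-\lambda T/2}+\eta\delta|\tau|\big).
\end{equation}

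\emph{Comparing the Jacobians.} Identify $T_{x'_n}M$ with $T_{x_n}M$ by parallel transport, and write $Dg'(x'_n)=A_n(I+\Delta_n)$. For $n\ne0$ we have $\|\Delta_n\|=O(\|v_n\|+\|v_{n+1}\|)$, and the same holds for $n=0$ at a border point.

Near a point $x'_0$ that is not on the border, the two vector fields differ by $\tau X_q$. Their trajectories from $x'_0$ differ by $O(\eta\delta|\tau|)$, and their second derivatives are $O(\eta/\delta)$. The variational equation therefore gives
$$D\Phi_{t'}(x'_0)=D\Phi_t(x'_0)\big(I+\eta\tau B_q+O(\eta^2|\tau|)\big).$$
Omitting the term with $B_q$ at border points, we have in all cases
\begin{equation}\label{delta}
\Delta_0=\eta\tau B_q+o(\eta|\tau|)+O(\Sigma),\qquad\sum_{n\ne0}\|\Delta_n\|=O(\Sigma).
\end{equation}

The space $E^u_{g'}(x'_n)$ is the graph of a linear map $H_n:E^u_g(x_n)\to E^{cs}_g(x_n)$. By \eqref{sigma} and continuity of the splitting, $\|H_n\|=o(1)$ uniformly. The map $I+\Delta_n$ changes this graph by $O(\|\Delta_n\|)$, and $A_n$ acts linearly on graphs. Domination then gives
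$$\|H_n\|=O\Big(\gamma^{n+T}+\sum_{-T\le a<n}\gamma^{n-a}\|\Delta_a\|\Big).$$
In particular, $\|H_{\pm T/2}\|=O(\gamma^{T/2}+\Sigma)$.

Let $\Pi_n$ be the projection onto $E^u_g(x_n)$ along $E^{cs}_g(x_n)$. Measure volumes in the graphs by projecting with $\Pi_n$. The logarithm of the Jacobian of $Dg'$ on $E^u_{g'}(x'_n)$ then becomes
$$\phi_g(x_n)+\log\det\big(I+\Pi_n\Delta_n(I+H_n)\big)\big|_{E^u_g(x_n)}
=\phi_g(x_n)+\tr(\Pi_n\Delta_n)+o(\|\Delta_n\|).$$
Let $S_{ij}=\sum\phi_g(x_n)$ and $S'_{ij}=\sum\phi_{g'}(x'_n)$, both sums over $-T/2\le n<T/2$. The change of volumes affects $S'_{ij}$ only by boundary terms of size $O(\|H_{-T/2}\|+\|H_{T/2}\|)$. Also $\tr(\Pi_0B_q)=1+o(1)$. By \eqref{sigma} and \eqref{delta},
\begin{equation}\label{diff}
S'_{ij}-S_{ij}=\eta\tau(1+o(1))+O(e^{-2\beta T}).
\end{equation}

On the other hand, (G1), (G3) and H\"older continuity give
$$S_{ij}-S_{i0}-S_{0j}+S_{00}=O(e^{-\alpha\lambda T/2})=O(e^{-2\beta T}),$$
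and the same holds for $S'$. Subtract the two relations and use \eqref{diff}, recalling that $\tau=0$ on the border. For $i,j\ge1$ we obtain $\eta|\tau|=O(e^{-2\beta T})$. Since $\eta=e^{-2s\sqrt T}$, this proves \eqref{claim} for large $T$.
\end{proof}

\begin{thm}\label{thmB}
Let $2\le r\le\infty$. For every $f$ in a $C^r$ residual subset of $\cP^r$, the following hold.
\begin{enumerate}
\item Every invariant foliation tangent to $E^s\oplus E^c$ is singular on $\cH^+$, and every invariant foliation tangent to $E^c\oplus E^u$ is singular on $\cH^-$.
\item If $f$ is dynamically coherent, then $W^c$ is singular on $\cH$. In particular, $W^c$ is not absolutely continuous if $m(\cH)>0$, and it is pathological if $m(\cH)=1$.
\end{enumerate}
\end{thm}

\begin{proof}
For each of the countably many pairs $(\ell,\lambda)$, cover $\cP^r$ by countably many neighborhoods $\cV$ given by Proposition \ref{generic}. From each of them remove the maps having a grid with the corresponding $k$ and $\rho$, and with $c=1/n$ for some $n\ge1$. We have removed a meager set. By Proposition \ref{rigid}, the remaining maps satisfy the first half of (1). The second half follows by applying this to inverses. Statement (2) follows from (1) and Lemma \ref{fubini}, applied to $f$ and to $f^{-1}$.
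\end{proof}

\section{Examples}

We return to the setting of \cite[Section 5]{SX}. Let $A$ be an automorphism of $\T^d$ with a dominated splitting $E^1\oplus E^2\oplus E^3$. Theorem \ref{thmA} shows that the maps whose intermediate foliation is not absolutely continuous contain a $C^1$ open and dense subset of a whole neighborhood of $A$. No expansion of $E^2$ and no condition on the action in homology are needed.

For hyperbolic $A$ we can also reach the $C^\infty$ topology. We use two facts about the entropy $h_m(f,W)$ along an invariant uniformly expanding foliation $W$. For $f$ of class $C^2$ one has $h_m(f,W)\le\La_{TW}(f)$, with equality exactly when the conditional measures of $m$ on the leaves are absolutely continuous. This is the Pesin formula along $W$; see \cite{LY} and \cite{SY}. Also, by a theorem of Yang \cite{Y}, $h_m(f,W)$ is upper semicontinuous when $f$ varies in the $C^1$ topology and the foliation boxes of $W$ vary continuously, with plaques varying in the $C^1$ topology.

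\begin{cor}
Suppose that $A$ contracts $E^1$ and expands $E^2$ and $E^3$, and let $2\le r\le\infty$. There is a $C^1$ neighborhood $\mathcal N$ of $A$ in $\Diff^r_m(\T^d)$ in which the maps with pathological weak unstable foliation $W^2$ form a $C^1$ open and $C^r$ dense set.
\end{cor}

\begin{proof}
For small $\mathcal N$, every $f\in\mathcal N$ is Anosov and ergodic. It is dynamically coherent, and $W^2_f$ depends continuously on $f$ in the above sense \cite{HPS}. Since $m(\cH)=1$, density follows from Theorem \ref{thmB}.

The construction of the densities in the proof of Proposition \ref{rigid} applies to any invariant foliation. By ergodicity, either $W^2_f$ is pathological or the conditional measures on its leaves are absolutely continuous. So $W^2_f$ is pathological exactly when $h_m(f,W^2_f)<\La_{E^2}(f)$. The left side is upper semicontinuous and the right side is continuous, so this condition is $C^1$ open.
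\end{proof}

Theorem \ref{thmB} also applies far from linear maps. On the $C^1$ open and dense subset of $\cP^r$ found in \cite{ACW2}, we have $m(\cH)=1$. Within that set, the dynamically coherent maps whose center foliation is not pathological are therefore $C^r$ meager.

When $d_2=1$, ergodicity holds on a $C^r$ open and dense subset of $\cP^r$, by \cite{RRU2}. Together with Theorem \ref{thmB}, this gives the following statement, in which the leaves may be noncompact and may grow at any rate.

\begin{cor}
Let $d_2=1$ and $2\le r\le\infty$. If a $C^r$ generic $f\in\cP^r$ is dynamically coherent, then either its center exponent vanishes almost everywhere or its center foliation is pathological.
\end{cor}

\end{document}
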